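\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathcal{F}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\pmatmed}{\textsf{PMatMed}}
\newcommand{\upmatmed}{\textsf{UniPMatMed}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\spn}{\mathrm{span}}
\newcommand{\LP}{\mathrm{LP}}

\title{Tight Bicriteria Bounds for Priority Matroid Median}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Priority Matroid Median asks for an independent set of facilities that
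minimizes opening plus connection cost and serves every client $j$ within
its radius $r_j$. An $(\alpha,\beta)$-approximation may dilate the radii by
$\alpha$ and exceed the optimum cost by a factor $\beta$. Dilation $3$ is
necessary. Bajpai and Chekuri gave a $(21,12)$-approximation and
conjectured that $(3,O(1))$ is possible, which they left open even for
uniform radii and partition matroids.

We determine the approximation threshold at dilation $3$ when any two
distinct radii differ by a factor of at least $2$. For every matroid there
is a deterministic $(3,3+\epsilon)$-approximation, and a
$(3,3-\epsilon)$-approximation is NP-hard already for partition matroids
and radii in $\{1,2\}$. In particular the conjecture holds for uniform
radii. The lower bound extends to a trade-off: dilation $\alpha$ forces
$\beta\ge(\alpha+3)/(\alpha-1)$. For arbitrary radii the same algorithm is a
$(2+\sqrt5,\,3+\epsilon)$-approximation.
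\end{abstract}

\section{Introduction}

In center-based clustering we are given facilities $\F$ and clients $\mC$
in a metric space, and we open a set $S\subseteq\F$. Write $d(j,S)$ for the
distance from $j$ to the nearest member of $S$. The median objective
measures the total of these distances and the center objective measures the
largest. A planner often cares about both, and is also restricted in which
facilities may be opened together.

Priority Matroid Median ($\pmatmed$), introduced by Bajpai and
Chekuri~\cite{BC}, combines these concerns. The set $S$ must be independent
in a matroid $\M$ on $\F$, and each client $j$ must have $d(j,S)\le r_j$ for
a given radius $r_j$. Subject to this we minimize opening plus connection
cost. Without the radii this is Matroid Median~\cite{KKNSS}. When all radii
are equal the problem is called $\upmatmed$.

Feasibility alone is NP-hard, so one looks for bicriteria guarantees. An
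\emph{$(\alpha,\beta)$-approximation} runs in polynomial time and either
correctly reports infeasibility or returns an independent set $S$ with
$d(j,S)\le\alpha r_j$ for all $j$ and cost at most $\beta$ times the optimum
for the original radii. We call $\alpha$ the \emph{dilation}. This paper
studies which pairs $(\alpha,\beta)$ are attainable.

\subsection{Motivation, Applications to Fair Clustering, and Related Work}

Radii express individual fairness, since each client receives its own
service guarantee~\cite{Plesnik,JKL}. A partition matroid expresses quotas
on groups of facilities, or storage limits in data placement. It is natural
to ask whether the two kinds of constraint are harder together than apart.

\smallskip\noindent{\bf Matroid Median.}
Swamy~\cite{Swamy} gave an $8$-approximation, and Krishnaswamy, Li and
Sandeep~\cite{KLS} obtained $7.081$. Etesami~\cite{Etesami} recently
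obtained $1+2e\approx6.44$ for data placement. The problem inherits the
hardness $1+2/e$ of $k$-Median~\cite{JMS}, and that bound was recently shown
to be tight for $k$-Median~\cite{OAI}.

\smallskip\noindent{\bf Priority clustering.}
Alamdari and Shmoys~\cite{AS} gave a $(4,8)$-approximation for $k$-Median
with a common radius. Vakilian and Yal\c{c}{\i}ner~\cite{VY} obtained
$(3,7.081+\epsilon)$ for individually fair $k$-Median. With arbitrary radii
and no matroid, Dabas, Khuller and Maiti~\cite{DKM} obtained $(3,1.725)$.
Under a matroid constraint, Kamiyama~\cite{Kamiyama} gave $(11,16)$ for
$\upmatmed$. Bajpai and Chekuri~\cite{BC} gave $(9,8)$ and
$(5+8\epsilon,4+2/\epsilon)$ for $\upmatmed$, and $(21,12)$ and $(36,8)$ for
$\pmatmed$. They conjectured that $\pmatmed$ has a
$(3,O(1))$-approximation, and singled out uniform radii with a partition
matroid as an open case.

The earlier lower bounds that we know of treat the criteria separately:
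$\alpha\ge3$ comes from $k$-Supplier~\cite{HS}, and $\beta\ge1+2/e$ comes
from $k$-Median.

\subsection{Results and Technical Contribution}

Our first result shows that the two criteria conflict.

\begin{theorem}\label{thm:hard}
Fix $\alpha\ge3$ and $\beta<\frac{\alpha+3}{\alpha-1}$. Unless
$\mathrm P=\mathrm{NP}$, there is no $(\alpha,\beta)$-approximation for
$\pmatmed$. This holds for partition matroids, zero opening costs, unit
demands, and radii in $\{1,R\}$ for any fixed rational $R>(\alpha-1)/2$.
\end{theorem}

The bound is $3$ at dilation $3$ and $2$ at dilation $5$. It exceeds
$1+2/e$ for all $\alpha<1+2e$. The matroid is essential, since $(3,1.725)$
is attainable without it. Our second result matches the bound at the least
possible dilation.

\begin{theorem}\label{thm:alg}
For every $\epsilon>0$ and every matroid given by an independence oracle,
$\pmatmed$ has a deterministic
\begin{enumerate}
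\item[(a)] $(3,3+\epsilon)$-approximation if any two distinct radii differ
by a factor of at least $2$, and in particular for $\upmatmed$;
\item[(b)] $(2+\sqrt5,\,3+\epsilon)$-approximation for arbitrary radii.
\end{enumerate}
The cost is measured against the natural LP relaxation. The running time is
polynomial in the input size and $1/\epsilon$.
\end{theorem}

Taking $\alpha=3$ and $R=2$ in Theorem~\ref{thm:hard} gives an exact
threshold.

\begin{corollary}\label{cor:tight}
Assume $\mathrm P\ne\mathrm{NP}$. For $\pmatmed$ with distinct radii at
least a factor $2$ apart, the least attainable dilation is $3$, and the
infimum of the cost factors attainable at that dilation is $3$.
\end{corollary}

\begin{remark}
We do not settle the conjecture of~\cite{BC} for arbitrary radii, where our
dilation is $2+\sqrt5<4.24$. Theorem~\ref{thm:hard} shows that the constant
in that conjecture cannot be below $3$. Also, the lower bound uses two
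radius values. They may be arbitrarily close when $\alpha=3$, but for
exactly uniform radii we only know that the threshold lies in $[1+2/e,3]$.
\end{remark}

We now outline the proofs. The algorithm is an ascending auction. It admits
a facility when nearby clients can pay its price. If this creates a
circuit, the member of the circuit with the lowest bid is evicted and
prices rise. Evictions are dictated by the matroid and bear no relation to
the metric. The payments must therefore give a feasible dual solution
whichever of the admitted facilities survive.

The main difficulty is that a client may pay for one facility, and a
violated radius constraint may later force a second facility to open near
it. We prevent double payment by capping every client's offer in advance,
using the distance that the radius constraints will guarantee to it. The
inequality that makes this cap work, \eqref{eq:key} below, has no slack at
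$\alpha=\beta=3$.

For the lower bound we use clients of negligible total demand whose radius
constraints act as a second partition matroid. Every solution of dilation
$\alpha$ must then be a perfect matching. The remaining clients measure a
coverage function of that matching, and it is NP-hard to distinguish full
coverage from almost none.

Several ingredients come from earlier work. The critical radius of a
facility adapts that of Mettu and Plaxton~\cite{MP}, and the dual
accounting follows Jain and Vazirani~\cite{JV}. Ascending auctions go back
to~\cite{KC,DGS}. Auctions for matroid intersection appear
in~\cite{HK,Terao}, and our rule that prices an element by the lowest bid on
its circuit is the one used in~\cite{Terao}. Chekuri et al.~\cite{CRSVZ}
showed that submodular maximization over perfect matchings is equivalent,
up to constant factors, to submodular orienteering. We use the same link
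between paths and matchings, with a recursion in the style of Halperin and
Krauthgamer~\cite{HalK} and a standard set cover gadget~\cite{LY,Feige}.
Because we need perfect completeness and NP-hardness, we prove the required
gap directly.

\medskip\noindent{\bf Organization:}
Section~\ref{sec:prelim} fixes notation and describes a filtering step.
Section~\ref{sec:alg} proves Theorem~\ref{thm:alg}.
Section~\ref{sec:uni} records consequences for uniform radii.
Section~\ref{sec:hard} proves Theorem~\ref{thm:hard}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Matroids}

Let $\M=(\F,\I)$ have rank function $r_\M$. The span of $X\subseteq\F$ is
$\spn(X)=\{i: r_\M(X+i)=r_\M(X)\}$. We use the following standard
facts~\cite{Schrijver}. If $S$ is independent and
$s\in\spn(S)\setminus S$, then $S+s$ contains a unique circuit $K$. For
$X\subseteq S$ we have $s\in\spn(X)$ exactly when $K-s\subseteq X$. In that
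case, for any $e\in K-s$, the set $X+s-e$ is independent and has the same
span as $X$. The matroid polytope is
\[
\mathcal P_\M=\{y\in\mathbb R_{\ge0}^{\F} : y(X)\le r_\M(X)\text{ for all }X\subseteq\F\},
\qquad\text{where } y(X)=\textstyle\sum_{i\in X}y_i .
\]
Loops can never be opened, so we delete them.

\subsection{Priority Matroid Median}

\begin{definition}[$\pmatmed$]
An instance consists of a metric $(\F\cup\mC,d)$, a matroid $\M=(\F,\I)$,
opening costs $f_i\ge0$, demands $a_j\ge0$, and radii $r_j\ge0$, all
rational. The goal is to minimize
$\cost(S)=\sum_{i\in S}f_i+\sum_{j\in\mC}a_j\,d(j,S)$ over $S\in\I$ with
$d(j,S)\le r_j$ for all $j$.
\end{definition}

We assume $\mC\neq\emptyset$ and write $n=|\F|$, $z^+=\max\{z,0\}$,
$d(\cdot,\emptyset)=\infty$, and $B_j=\{i\in\F: d(i,j)\le r_j\}$. Both parts
of Theorem~\ref{thm:alg} follow from one statement about the following class
of instances.

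\begin{definition}[separation]\label{def:sep}
Let $\alpha\ge3$. An instance is \emph{$\alpha$-separated} if, whenever
$B_j\cap B_k\ne\emptyset$ and $r_j\le r_k$,
\[
r_k\le\frac{\alpha-1}{2}\,r_j
\qquad\text{or}\qquad
r_k\ge\frac{\alpha+1}{\alpha-1}\,r_j .
\]
\end{definition}

For $\alpha=3$ the two coefficients are $1$ and $2$, so the instances in
Theorem~\ref{thm:alg}(a) are $3$-separated. For $\alpha=2+\sqrt5$ both
equal $(1+\sqrt5)/2$, so every instance is $(2+\sqrt5)$-separated.

\subsection{LP Relaxation for $\pmatmed$}

We use the relaxation of~\cite{BC}:
\begin{align*}
\min\quad & \sum_i f_iy_i+\sum_{i,j}a_j\,d(i,j)\,x_{ij}\\
\text{s.t.}\quad & \sum_{i}x_{ij}=1\ \ \forall j,\qquad
0\le x_{ij}\le y_i\ \ \forall i,j,\qquad
x_{ij}=0\ \ \forall j,\ i\notin B_j,\qquad y\in\mathcal P_\M .
\end{align*}
It is solvable in polynomial time. If it is infeasible, we report that the
instance is infeasible. Otherwise fix an optimum solution $(x,y)$, of value
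$\LP$. Note that $y(B_j)\ge1$ for every client $j$. Put
\[
Z=\sum_if_iy_i+3\sum_{i,j}a_j\,d(i,j)\,x_{ij}\ \le\ 3\,\LP .
\]

\subsection{Filtering}

Fix an $\alpha$-separated instance. Say that $j$ \emph{dominates} $k$ if
$B_j\cap B_k\neq\emptyset$, $r_j<r_k$, and
$(\alpha+1)r_j\le(\alpha-1)r_k$. Let $H$ be the set of undominated clients.
It contains every client of minimum radius. We filter only the radius
constraints, and all clients keep their demands.

\begin{lemma}\label{lm:filter}
(a) If $d(h,S)\le\alpha r_h$ for all $h\in H$, then $d(k,S)\le\alpha r_k$
for all $k\in\mC$.
(b) If $h,h'\in H$ and $B_h\cap B_{h'}\ne\emptyset$, then
$d(h,i)\le\alpha r_h$ for all $i\in B_{h'}$.
\end{lemma}

\begin{proof}
For (a), use induction on the radius. If $j$ dominates $k$, then
$d(k,S)\le(r_k+r_j)+\alpha r_j\le\alpha r_k$.

For (b), we have $d(h,i)\le r_h+2r_{h'}$. If $r_{h'}\le r_h$, this is at
most $3r_h$. Otherwise, since $h$ does not dominate $h'$, separation gives
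$2r_{h'}\le(\alpha-1)r_h$.
\end{proof}

\section{An $(\alpha,3+\epsilon)$-approximation for Priority Matroid Median}
\label{sec:alg}

Throughout this section the instance is $\alpha$-separated, and $\alpha$ is
rational or equal to $2+\sqrt5$. In the latter case we compute exactly in
$\mathbb Q(\sqrt5)$. Fix a rational $\epsilon\in(0,1]$. If $\LP>0$, the
\emph{price increment} is $\Delta=\epsilon\,\LP/n$. If $\LP=0$, choose
$\Delta>0$ so that $n\Delta$ is smaller than every positive number among the
$f_i$ and the $a_jd(i,j)$. Apart from the feasibility test, this is the
algorithm's only use of the LP.

\subsection{Prices}

We maintain an independent set $S$, initially empty, with an integer
\emph{bid} $\ell_s\ge1$ for each $s\in S$. For $m\ge1$ let
$S_m=\{s\in S:\ell_s\ge m\}$. Let $\lambda_i$ be the largest $m$ with
$i\in\spn(S_m)$, or $0$ if there is none. It is finite because $\M$ has no
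loops. The \emph{price} of facility $i$ is
\[
p_i=f_i+\Delta\lambda_i .
\]
To \emph{admit} a facility $s\notin S$, set $\ell_s=\lambda_s+1$ and add $s$
to $S$. If this creates a circuit $K$, evict an element of $K-s$ with the
smallest bid.

\begin{lemma}\label{lm:price}
An admission keeps $S$ independent, increases $\sum_{s\in S}\ell_s$ by
exactly one, and decreases no price. At all times
$\sum_iy_i\lambda_i\le\sum_{s\in S}\ell_s$.
\end{lemma}

\begin{proof}
If no circuit arises, then $\lambda_s=0$ and the first sentence is clear.
Otherwise $s\in\spn(S_m)$ exactly when $K-s\subseteq S_m$, so the evicted
element $e$ has bid $\lambda_s$. For $m\le\lambda_s$ the set $S_m$ becomes
$S_m+s-e$, which is independent and has the same span. For $m>\lambda_s$ the
set $S_m$ loses no element. This proves the first sentence. Finally, the
sets $\spn(S_m)$ are nested, so
\[
\sum_iy_i\lambda_i=\sum_{m\ge1}y(\spn(S_m))\le\sum_{m\ge1}|S_m|
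=\sum_{s\in S}\ell_s .\qedhere
\]
\end{proof}

\subsection{Choosing a Facility to Admit}

For each client $j$ define the \emph{cap}
\[
u_j=\min_{h\in H}\big(d(j,h)+\alpha r_h\big).
\]
Every set $S$ of dilation $\alpha$ has $d(j,S)\le u_j$. For a facility $i$
and $t\in[0,\infty]$, define the \emph{offer} of $j$ per unit of demand, and
the total offer, by
\[
b_j(i,t)=\Big(\min\{t+d(i,j),\,u_j\}-3d(i,j)\Big)^+,
\qquad
P_i(t)=\sum_{j\in\mC}a_j\,b_j(i,t).
\]
These functions do not change during the algorithm. Each $P_i$ is
continuous, nondecreasing, piecewise linear and eventually constant, and
$P_i(0)=0$. The \emph{critical radius} of $i$ is
\[
\rho_i=\sup\{t\ge0: P_i(t)\le p_i\}\in[0,\infty].
\]
Thus $P_i(\rho_i)\le p_i$, with equality if $\rho_i$ is finite. Since prices
never decrease, neither do critical radii. Call $i$ \emph{ready} if
$d(i,S)>\rho_i$. A ready facility has a finite critical radius.

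\begin{algorithm}[ht]
\caption{Auction for $\pmatmed$}\label{alg:auction}
\begin{algorithmic}[1]
\State $S\gets\emptyset$
\Loop
  \If{some facility is ready} \Comment{cost step}
     \State let $s$ be a ready facility with the smallest $\rho_s$
     \State record $t_s\gets\rho_s$ and $\mu_s\gets0$
  \ElsIf{some $h\in H$ has $d(h,S)>\alpha r_h$} \Comment{radius step}
     \State let $s$ minimize $p_i-P_i(2r_h)$ over $i\in B_h$
     \State record $t_s\gets2r_h$, \ $\mu_s\gets p_s-P_s(2r_h)$, and the \emph{sponsor} $h(s)\gets h$
  \Else\ \Return $S$
  \EndIf
  \State admit $s$ \label{ln:admit}
\EndLoop
\end{algorithmic}
\end{algorithm}

Algorithm~\ref{alg:auction} admits one facility per iteration. In a radius
step, every $i\in B_h$ satisfies
\begin{equation}\label{eq:radstep}
\rho_i\ \ge\ d(i,S)\ >\ (\alpha-1)r_h\ \ge\ 2r_h ,
\end{equation}
so $\mu_s\ge0$. In both kinds of step $d(s,S)>t_s\ge0$, so $s\notin S$ and
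the admission is well defined. The record of an evicted facility is
discarded. By construction, the price of $s$ at the moment it is chosen is
\[
q_s:=P_s(t_s)+\mu_s .
\]
We think of client $j$ as paying $a_jb_j(s,t_s)$ toward $s$, and of the
sponsor, if there is one, as paying $\mu_s$. For $s\in S$ we have
\begin{equation}\label{eq:q}
q_s=f_s+\Delta(\ell_s-1).
\end{equation}

\subsection{A Feasible Dual Solution}

We examine the algorithm at two kinds of moment. At a \emph{final} moment it
is about to return, and we put $T=S$. At an \emph{intermediate} moment it is
about to execute line~\ref{ln:admit}, and we put $T=S+s$. Prices and
critical radii refer to that moment. Order $T$ by the time at which each
member was last chosen. An earlier member of $T$ was then in $S$ when a
later member was chosen.

\begin{lemma}\label{lm:inv}
The following hold for every $s\in T$.
\begin{enumerate}
\item[(a)] $d(s,s')>t_s$ for every earlier $s'\in T$.
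\item[(b)] $t_s\le\rho_i+d(i,s)$ for every facility $i$.
\item[(c)] If $s$ has sponsor $h$, then $d(h,s')>\alpha r_h$ for every
earlier $s'\in T$, and $P_i(2r_h)+\mu_s\le p_i$ for every $i\in B_h$.
\end{enumerate}
Moreover, the balls $B_{h(s)}$ of the sponsored members of $T$ are pairwise
disjoint.
\end{lemma}

\begin{proof}
Prices and critical radii never decrease, so it suffices to check (a)--(c)
at the time $s$ is chosen. Part (a) follows from $d(s,S)>t_s$, and part (c)
follows from the rule for a radius step.

For (b), if $i$ is ready then the step is a cost step, and
$t_s=\rho_s\le\rho_i$. If $i$ is not ready, then
$t_s<d(s,S)\le d(s,i)+d(i,S)\le d(s,i)+\rho_i$.

Finally, suppose that $s'$ is earlier than $s$ and $B_{h(s')}$ meets
$B_{h(s)}$. Since $s'\in B_{h(s')}$, Lemma~\ref{lm:filter}(b) gives
$d(h(s),s')\le\alpha r_{h(s)}$, contradicting (c).
\end{proof}

Call $j$ a \emph{payer} if $b_j(s,t_s)>0$ for some $s\in T$. Define
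\[
v_j=\begin{cases}
d(j,T)+\sum_{s\in T}b_j(s,t_s) & \text{if $j$ is a payer or the moment is final,}\\
0&\text{otherwise.}
\end{cases}
\]
A client can pay toward many facilities, but the first payment controls the
total.

\begin{lemma}\label{lm:telescope}
Let $j$ be a payer, and let $s_1$ be the earliest member of $T$ with
$b_j(s_1,t_{s_1})>0$. Then
\[
v_j\le\min\big\{t_{s_1}-d(j,s_1),\ \ u_j-2d(j,s_1)\big\}.
\]
\end{lemma}

\begin{proof}
Let $s_1,\dots,s_m$ be the members of $T$ to which $j$ makes a positive
offer, in order, and let $\delta_l=d(j,s_l)$. For $l\ge2$,
Lemma~\ref{lm:inv}(a) gives
$t_{s_l}<d(s_l,s_{l-1})\le\delta_l+\delta_{l-1}$. Hence
\[
b_j(s_l,t_{s_l})\le t_{s_l}-2\delta_l<\delta_{l-1}-\delta_l .
\]
Summing over $l\geq 2$ and using $d(j,T)\le\delta_m$ gives
$v_j\le b_j(s_1,t_{s_1})+\delta_1$. The first offer is positive, so it
equals $\min\{t_{s_1}-2\delta_1,\ u_j-3\delta_1\}$.
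\end{proof}

\begin{lemma}\label{lm:dual}
For every facility $i$,
\[
\sum_{j\in\mC}a_j\big(v_j-3d(i,j)\big)^+
\ +\sum_{\substack{s\in T\text{ sponsored}\\ i\in B_{h(s)}}}\mu_s\ \le\ p_i .
\]
\end{lemma}

\begin{proof}
Clients with $v_j=0$ contribute nothing, and we ignore them. So a non-payer
needs attention only at a final moment. All clients have $v_j\le u_j$. For
payers this is Lemma~\ref{lm:telescope}, and for non-payers it holds because
the returned set serves every $h\in H$ within $\alpha r_h$. By
Lemma~\ref{lm:inv}, the second sum has at most one term.

\smallskip\noindent\emph{Case 1: the second sum is empty.}
We claim that $v_j\le\rho_i+d(i,j)$. For a payer,
Lemmas~\ref{lm:telescope} and~\ref{lm:inv}(b) give
\[
v_j\le t_{s_1}-d(j,s_1)\le\rho_i+d(i,s_1)-d(j,s_1)\le\rho_i+d(i,j).
\]
For a non-payer, $v_j=d(j,S)\le d(i,j)+d(i,S)\le d(i,j)+\rho_i$, since no
facility is ready at a final moment. Therefore
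$(v_j-3d(i,j))^+\le b_j(i,\rho_i)$ for all $j$, and the left side is at most
$P_i(\rho_i)\le p_i$.

\smallskip\noindent\emph{Case 2: $i\in B_h$, where $h$ sponsors $s\in T$.}
Then $d(i,s)\le2r_h=t_s$. We claim that
\begin{equation}\label{eq:claim}
v_j\le\max\{2r_h+d(i,j),\ 3d(i,j)\}.
\end{equation}
For a non-payer, $v_j\le d(j,s)\le d(i,j)+2r_h$. For a payer, compare the
facility $s_1$ of Lemma~\ref{lm:telescope} with $s$.
\begin{itemize}
\item If $s_1=s$, then $v_j\le t_s=2r_h$.
\item If $s_1$ is later than $s$, then Lemma~\ref{lm:inv}(a) gives
\[
v_j\le t_{s_1}-d(j,s_1)<d(s_1,s)-d(j,s_1)\le d(j,s)\le d(i,j)+2r_h .
\]
\item If $s_1$ is earlier than $s$, then Lemma~\ref{lm:inv}(c) gives
$d(j,s_1)>\alpha r_h-d(j,h)$. Since $u_j\le d(j,h)+\alpha r_h$,
\begin{equation}\label{eq:key}
v_j\le u_j-2d(j,s_1)\le3d(j,h)-\alpha r_h
\le3d(i,j)+(3-\alpha)r_h\le3d(i,j).
\end{equation}
\end{itemize}
This proves \eqref{eq:claim}. Together with $v_j\le u_j$ it gives
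$(v_j-3d(i,j))^+\le b_j(i,2r_h)$ for all $j$. The left side is therefore at
most $P_i(2r_h)+\mu_s$, which is at most $p_i$ by Lemma~\ref{lm:inv}(c).
\end{proof}

\subsection{Cost and Radius Analysis for $\pmatmed$}

One inequality bounds both the cost and the number of iterations.

\begin{lemma}\label{lm:master}
At every final or intermediate moment,
\[
\sum_ja_jv_j+\sum_{s\in T}\mu_s\ \le\ Z+\Delta\sum_{s\in S}\ell_s .
\]
\end{lemma}

\begin{proof}
Since $\sum_ix_{ij}=1$ and $x_{ij}\le y_i$,
\[
v_j\le3\sum_ix_{ij}\,d(i,j)+\sum_iy_i\big(v_j-3d(i,j)\big)^+ .
\]
A sponsored $s$ has $\mu_s\le\mu_s\,y(B_{h(s)})$, and any other $s$ has
$\mu_s=0$. Add these inequalities, with weight $a_j$ for client $j$, and
apply Lemma~\ref{lm:dual} to the coefficient of each $y_i$. This gives
\[
\sum_ja_jv_j+\sum_{s\in T}\mu_s
\le3\sum_{i,j}a_j\,d(i,j)\,x_{ij}+\sum_iy_ip_i
=Z+\Delta\sum_iy_i\lambda_i .
\]
Lemma~\ref{lm:price} finishes the proof.
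\end{proof}

\begin{theorem}\label{thm:sep}
On an $\alpha$-separated instance with a feasible LP,
Algorithm~\ref{alg:auction} stops after $O(n^2/\epsilon)$ iterations. It
returns an independent set $S$ with $d(j,S)\le\alpha r_j$ for all $j$ and
$\cost(S)\le(3+\epsilon)\,\LP$.
\end{theorem}

\begin{proof}
Consider the moment before $s$ is admitted. The left side of
Lemma~\ref{lm:master} is at least $\sum_{s'\in T}q_{s'}$. By \eqref{eq:q}
and $q_s=p_s$, this is at least
$\Delta\sum_{s'\in S}(\ell_{s'}-1)+\Delta\lambda_s$. Hence
\[
\lambda_s\le Z/\Delta+|S|\le3n/\epsilon+n .
\]
(If $\LP=0$ then $Z=0$.) So every bid is $O(n/\epsilon)$. The sum of the
bids grows by one in each iteration, which gives the bound on the number of
iterations.

The returned set is independent by Lemma~\ref{lm:price}. It has dilation
$\alpha$ by the stopping rule and Lemma~\ref{lm:filter}(a). At the final
moment the left side of Lemma~\ref{lm:master} equals
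\[
\sum_ja_j\,d(j,S)+\sum_{s\in S}q_s=\cost(S)+\Delta\sum_{s\in S}(\ell_s-1).
\]
Thus $\cost(S)\le Z+n\Delta$. If $\LP>0$, this is at most
$(3+\epsilon)\LP$. If $\LP=0$, the choice of $\Delta$ forces $\cost(S)=0$.
\end{proof}

Each iteration takes polynomial time. The prices need polynomially many
oracle calls. Each $\rho_i$ is found by scanning the breakpoints of $P_i$,
and it depends only on the input, $\Delta$ and the integer $\lambda_i$, so
bit lengths stay polynomial. Theorem~\ref{thm:alg} now follows by taking
$\alpha=3$ and $\alpha=2+\sqrt5$.

\section{Uniform Priority Matroid Median}\label{sec:uni}

Theorem~\ref{thm:alg}(a) proves the conjecture of~\cite{BC} for $\upmatmed$
under every matroid. It also covers the case in which some clients share a
radius $L$ and the others have no radius constraint: give the others a
common radius that exceeds both $2L$ and the diameter. By
Theorem~\ref{thm:hard}, whose proof does not use the larger radius in the
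soundness case, the cost factor $3$ is optimal at dilation $3$ for this
problem too. Leaving all clients unconstrained gives a
$(3+\epsilon)$-approximation for Matroid Median with opening costs.

Since the two factors agree, we also obtain a tight result for the sum of
the center and median objectives.

\begin{corollary}
Given $\theta\ge0$, the problem of minimizing
$\theta\max_jd(j,S)+\cost(S)$ over $S\in\I$ has a
$(3+\epsilon)$-approximation. It has no $(3-\epsilon)$-approximation unless
$\mathrm P=\mathrm{NP}$.
\end{corollary}

\begin{proof}
For each client--facility distance $L$, run Theorem~\ref{thm:alg}(a) with
all radii equal to $L$, and keep the best output. When $L$ is the largest
service distance of an optimum solution, both terms are within
$3+\epsilon$ of their values in that solution. With zero costs and demands
the problem contains $k$-Supplier, which is NP-hard to approximate below
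$3$~\cite{HS}.
\end{proof}

\section{A Lower Bound on the Cost and Radius Trade-off}\label{sec:hard}

We reduce from Label Cover. An instance is a bipartite graph with vertex set
$V=V_1\cup V_2$ and edge set $E$, an alphabet $[q]$, and a map
$\pi_e:[q]\to[q]$ for each edge. A labeling $\sigma:V\to[q]$ satisfies
$e=(v,v')\in V_1\times V_2$ if $\pi_e(\sigma(v))=\sigma(v')$.

\begin{theorem}[\cite{ALMSS,Raz}]\label{thm:lc}
For every $\delta>0$ there is a constant $q$ for which it is NP-hard to
distinguish \textsc{Yes} instances, where some labeling satisfies all edges,
from \textsc{No} instances, where every labeling satisfies at most a
$\delta$ fraction of the edges.
\end{theorem}

Fix $\alpha,\beta,R$ as in Theorem~\ref{thm:hard}. The ratio $(D+2)/D$
equals $(\alpha+3)/(\alpha-1)$ at $D=(\alpha-1)/2$. We can therefore choose
rationals $D$ and $\eta\in(0,1)$ with
\begin{equation}\label{eq:params}
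\frac{\alpha-1}{2}<D\le R,
\qquad
\beta\,(D+\eta)<D+2-2\eta .
\end{equation}
In particular $D>1$. Let $M=\lceil2/\eta\rceil$ and $\gamma=2^{-2M-1}$, and
let $\tau$ be an integer with $(1-\gamma)^\tau\le\eta/2$. Take a Label Cover
instance with $\delta=1/(2M^2)$. All these parameters, and $q$, are
constants.

\subsection{Stage 1: A Coverage Gadget}

Let $\Omega=E\times\{0,1\}^q$, with the uniform distribution. For $v\in V$
and $c\in[q]$ define
\[
A_{v,c}=\begin{cases}
\{(e,z): v\in e,\ z_{\pi_e(c)}=1\}& v\in V_1,\\
\{(e,z): v\in e,\ z_c=0\}& v\in V_2.
\end{cases}
\]
For a labeling $\sigma$ and $\omega\in\Omega$, let
$N_\sigma(\omega)=|\{v:\omega\in A_{v,\sigma(v)}\}|$.

\begin{lemma}\label{lm:gadget}
(a) Every labeling has $\mathbb E[N_\sigma]=1$.
(b) If $\sigma$ satisfies all edges, then $N_\sigma\equiv1$.
(c) In a \textsc{No} instance, for any nonempty set of at most $M$
labelings, with probability at least $\gamma$ all of them have
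$N_\sigma(\omega)=0$.
\end{lemma}

\begin{proof}
For $e=(v,v')$ we have
$N_\sigma(e,z)=z_{\pi_e(\sigma(v))}+1-z_{\sigma(v')}$. This gives (a)
and~(b).

For (c), let $L_v$ be the set of labels that the given labelings assign to
$v$. Call $e=(v,v')$ \emph{consistent} if
$\pi_e(L_v)\cap L_{v'}\ne\emptyset$. Choosing an independent uniform label
from each $L_v$ satisfies each consistent edge with probability at least
$1/M^2$. So at most half of the edges are consistent. For any other edge,
with probability at least $2^{-2M}$ the string $z$ is $0$ on $\pi_e(L_v)$
and $1$ on $L_{v'}$. In that event all the counts vanish.
\end{proof}

\subsection{Stage 2: Amplifying the Gap}

A \emph{history} of length $t\le\tau$ is a sequence
$w=((v_1,c_1),\dots,(v_t,c_t))$ of vertex--label pairs. It \emph{covers}
$\omega=(\omega_1,\dots,\omega_\tau)\in\Omega^\tau$ if
$\omega_l\in A_{v_l,c_l}$ for all $l\le t$. A \emph{strategy} assigns a
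labeling $\sigma_w$ to each history $w$ of length less than $\tau$. It
\emph{reaches} the empty history. Whenever it reaches a history $w$ of
length less than $\tau$, it also reaches the extension of $w$ by
$(v,\sigma_w(v))$ for every $v\in V$.

\begin{lemma}\label{lm:amplify}
In a \textsc{Yes} instance, some strategy reaches histories of length
$\tau$ that together cover $\Omega^\tau$. In a \textsc{No} instance, the
histories of length $\tau$ reached by any strategy cover at most an $\eta$
fraction of $\Omega^\tau$.
\end{lemma}

\begin{proof}
Fix a strategy and draw $\omega\in\Omega^\tau$ uniformly. Let $W_t$ be the
set of reached histories of length $t$ that cover $\omega$, and let
$X_t=|W_t|$. The set $W_t$ depends only on $\omega_1,\dots,\omega_t$, and
\[
X_0=1,\qquad X_{t+1}=\sum_{w\in W_t}N_{\sigma_w}(\omega_{t+1}).
\]
In a \textsc{Yes} instance, use one satisfying labeling for all $w$. Then
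$X_\tau\equiv1$ by Lemma~\ref{lm:gadget}(b).

Now consider a \textsc{No} instance. By Lemma~\ref{lm:gadget}(a), $(X_t)$ is
a nonnegative martingale. By Doob's maximal inequality it ever exceeds $M$
with probability at most $1/M$. Whenever $1\le X_t\le M$,
Lemma~\ref{lm:gadget}(c) gives $X_{t+1}=0$ with conditional probability at
least $\gamma$. The value $0$ is absorbing. Hence
$\Pr[X_\tau>0]\le1/M+(1-\gamma)^\tau\le\eta$.
\end{proof}

We next encode strategies as paths. For each history $w$ we define an
acyclic directed multigraph $G_w$ with one source and one sink. If $w$ has
length $\tau$, then $G_w$ is a single arc labeled $w$. Otherwise, for each
$v\in V$, join in parallel the $q$ graphs of the extensions of $w$ by
$(v,c)$, $c\in[q]$. Then join the resulting $|V|$ blocks in series to form
$G_w$. Let $G$ be the graph of the empty history. It has $(q|V|)^\tau$ arcs.

A source--sink path of $G_w$ crosses every block, using exactly one of the
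$q$ parallel branches. It thus chooses a labeling $\sigma_w$ and a
source--sink path in each chosen branch. By induction, the label sets of the
source--sink paths of $G$ are exactly the sets of histories of length $\tau$
reached by strategies.

\subsection{Stage 3: Constructing the $\pmatmed$ Instance}

Let $G$ have $N$ nodes. Call a node \emph{internal} if it is neither the
source nor the sink.

\begin{itemize}
\item \emph{Facilities.} There is one facility for each arc of $G$, with
the tail and head of that arc. Each internal node also has a \emph{skip}
facility, whose tail and head are both that node. Opening costs are zero.
\item \emph{Matroid.} A set is independent if its facilities have distinct
heads. This is a partition matroid.
\item \emph{Guards.} Each node other than the sink has one client, its
guard, of radius $1$. The guard is joined by an edge of length $1$ to every
facility whose tail is that node.
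\item \emph{Element clients.} Each $\omega\in\Omega^\tau$ has
$\lceil N/\eta\rceil$ clients of radius $R$. Each is joined by an edge of
length $D$ to every arc facility whose label covers $\omega$.
\end{itemize}
All demands are $1$. The metric is the shortest-path distance in this
bipartite graph, truncated at $2D+1$. The instance has polynomial size. Let
$Q$ be the number of element clients, so that $N\le\eta Q$.

\begin{lemma}\label{lm:rigid}
If $S$ is independent and serves every guard within distance $\alpha$, then
the arc facilities of $S$ form a source--sink path of $G$.
\end{lemma}

\begin{proof}
Each facility is adjacent to exactly one guard. A path from a guard to a
non-adjacent facility therefore passes through an element client and has
length at least $1+2D>\alpha$. So each of the $N-1$ nodes other than the
sink is the tail of a facility in $S$. There are only $N-1$ possible heads,
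and $S$ is independent. Hence each node other than the sink is the tail of
exactly one member of $S$, and each node other than the source is the head
of exactly one.

Now discard the skip facilities. One arc leaves the source, one arc enters
the sink, and every internal node has equal in-degree and out-degree, at
most one. Since $G$ is acyclic, these arcs form a single path.
\end{proof}

\subsection{Cost and Radius Analysis}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
In a \textsc{Yes} instance, take the path of the strategy from
Lemma~\ref{lm:amplify}. Open its arcs and the skip facilities of the nodes
not on it. This set is independent. It serves every guard within $1$ and
every element client within $D\le R$. So the instance is feasible, and its
optimum is at most $N+QD\le Q(D+\eta)$.

In a \textsc{No} instance, let $S$ be any independent set of dilation
$\alpha$. By Lemmas~\ref{lm:rigid} and~\ref{lm:amplify}, at most $\eta Q$
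element clients are adjacent to a member of $S$. Every element client is at
distance at least $D$ from every facility. Its distance to a non-adjacent
facility is at least $D+2$. Indeed, a connecting path has at least three
edges, the first of length $D$ and the others of length at least $1$, and
the truncation level $2D+1$ is at least $D+2$. Therefore
\[
\cost(S)\ge Q\,(D+2-2\eta).
\]

By \eqref{eq:params}, an $(\alpha,\beta)$-approximation returns an
independent set of dilation $\alpha$ and cost below $Q(D+2-2\eta)$ on every
\textsc{Yes} instance. On a \textsc{No} instance no such set exists. The
algorithm would thus decide the problem in Theorem~\ref{thm:lc}.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AS} S.~Alamdari and D.~Shmoys. A bicriteria approximation
algorithm for the $k$-center and $k$-median problems. WAOA, 2017.
\bibitem{ALMSS} S.~Arora, C.~Lund, R.~Motwani, M.~Sudan, and M.~Szegedy.
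Proof verification and the hardness of approximation problems.
\emph{J. ACM}, 1998.
\bibitem{BC} T.~Bajpai and C.~Chekuri. Bicriteria approximation algorithms
for priority matroid median. arXiv:2210.01888, 2022.
\bibitem{CRSVZ} C.~Chekuri, L.~Rohwedder, N.~Singer, J.~Vondr\'ak, and
R.~Zenklusen. Submodular maximization over bipartite perfect matchings and
matroid intersection bases. arXiv:2609.21696, 2026.
\bibitem{DKM} R.~Dabas, S.~Khuller, and M.~Maiti. Individually fair
facility location. arXiv:2611.16138, 2026.
\bibitem{DGS} G.~Demange, D.~Gale, and M.~Sotomayor. Multi-item auctions.
\emph{J. Political Economy}, 1986.
\bibitem{Etesami} S.~R. Etesami. An improved $(1+2e)$-approximation
algorithm for metric data placement. arXiv:2611.13224, 2026.
\bibitem{Feige} U.~Feige. A threshold of $\ln n$ for approximating set
cover. \emph{J. ACM}, 1998.
\bibitem{HalK} E.~Halperin and R.~Krauthgamer. Polylogarithmic
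inapproximability. STOC, 2003.
\bibitem{HS} D.~Hochbaum and D.~Shmoys. A unified approach to approximation
algorithms for bottleneck problems. \emph{J. ACM}, 1986.
\bibitem{HK} C.-C. Huang and Y.~Kobayashi. Auction-based algorithms for
matroid intersection: near-linear query complexity and constant-pass
semi-streaming. arXiv:2609.38685, 2026.
\bibitem{JMS} K.~Jain, M.~Mahdian, and A.~Saberi. A new greedy approach for
facility location problems. STOC, 2002.
\bibitem{JV} K.~Jain and V.~Vazirani. Approximation algorithms for metric
facility location and $k$-median problems using the primal-dual schema and
Lagrangian relaxation. \emph{J. ACM}, 2001.
\bibitem{JKL} C.~Jung, S.~Kannan, and N.~Lutz. Service in your
neighborhood: fairness in center location. FORC, 2020.
\bibitem{Kamiyama} N.~Kamiyama. The distance-constrained matroid median
problem. \emph{Algorithmica}, 2020.
\bibitem{KC} A.~Kelso and V.~Crawford. Job matching, coalition formation,
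and gross substitutes. \emph{Econometrica}, 1982.
\bibitem{KKNSS} R.~Krishnaswamy, A.~Kumar, V.~Nagarajan, Y.~Sabharwal, and
B.~Saha. The matroid median problem. SODA, 2011.
\bibitem{KLS} R.~Krishnaswamy, S.~Li, and S.~Sandeep. Constant
approximation for $k$-median and $k$-means with outliers via iterative
rounding. STOC, 2018.
\bibitem{LY} C.~Lund and M.~Yannakakis. On the hardness of approximating
minimization problems. \emph{J. ACM}, 1994.
\bibitem{MP} R.~Mettu and C.~G. Plaxton. The online median problem.
\emph{SIAM J. Comput.}, 2003.
\bibitem{OAI} OpenAI. The approximation threshold for metric $k$-median.
Preprint, github.com/openai/math, September 2026.
\bibitem{Plesnik} J.~Plesn\'ik. A heuristic for the $p$-center problem in
graphs. \emph{Discrete Appl. Math.}, 1987.
\bibitem{Raz} R.~Raz. A parallel repetition theorem. \emph{SIAM J.
Comput.}, 1998.
\bibitem{Schrijver} A.~Schrijver. \emph{Combinatorial Optimization:
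Polyhedra and Efficiency}. Springer, 2003.
\bibitem{Swamy} C.~Swamy. Improved approximation algorithms for matroid and
knapsack median problems and applications. \emph{ACM Trans. Algorithms},
2016.
\bibitem{Terao} T.~Terao. A faster auction algorithm for weighted matroid
intersection. arXiv:2610.00920, 2026.
\bibitem{VY} A.~Vakilian and M.~Yal\c{c}{\i}ner. Improved approximation
algorithms for individually fair clustering. AISTATS, 2022.
\end{thebibliography}

\end{document}
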